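\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}

\newcommand{\N}{\mathbb{N}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\Q}{\mathcal{Q}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\vp}{\varepsilon}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\ran}{ran}

\begin{document}

\title{A Banach Space of Type 2 without Reflexive Subspaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For each $q>2$ we construct a Banach space of type $2$ and cotype $q$ all of
whose infinite dimensional subspaces have nonseparable dual. Thus a $B$-convex
space need not contain an infinite dimensional reflexive subspace.
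\end{abstract}

\maketitle

\section{Introduction}

How much reflexivity is forced by the local geometry of a Banach space? A space
is called $B$-convex if it does not contain $\ell_1^n$'s uniformly or,
equivalently, if it has type $p$ for some $p>1$ (see \cite{M}). R.C. James
\cite{J2} raised the question whether such spaces are reflexive. He later found
a counterexample \cite{J3}, and then one of type $2$ \cite{J5}. G. Pisier and
Q. Xu \cite{PX} obtained nonreflexive spaces of type $2$ and cotype $q$ for
every $q>2$. Theirs are real interpolation spaces, and they have many reflexive
subspaces. There remains the hereditary form of the question: \emph{must every
infinite dimensional $B$-convex space contain an infinite dimensional reflexive
subspace?} To our knowledge this has been open, even for spaces of type $2$.

Neither $c_0$ nor $\ell_1$ embeds in a $B$-convex space. So this is the
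$B$-convex case of the classical problem whether every Banach space contains
$c_0$, $\ell_1$ or a reflexive subspace. By \cite{J1}, a counterexample can have
no unconditional basic sequence. The first space without such a sequence is due
to W.T. Gowers and B. Maurey \cite{GM}. It is Hereditarily Indecomposable (HI),
that is, none of its subspaces is the direct sum of two infinite dimensional
subspaces. Gowers \cite{G1} then settled the classical problem, with a space
which does not contain $\ell_1$ and all of whose subspaces have nonseparable
dual. Further spaces without $c_0$, $\ell_1$ or reflexive subspaces were built by
S.A. Argyros and A. Tolias \cite{AT} and by Argyros and P. Motakis
\cite{AM1,AM2}. As far as we know, none of them has been shown to be $B$-convex.

In the other direction, HI spaces have been made to satisfy some of the
inequalities of Hilbert space. V. Ferenczi \cite{F} used complex interpolation
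to obtain a uniformly convex one. G. Androulakis and K. Beanland \cite{AB}
constructed an asymptotic $\ell_2$ one whose blocks satisfy an upper
$\ell_2$-estimate. In both cases the added property implies reflexivity.

We fix some notation. Scalars are real, and subspaces are closed and infinite
dimensional. We write $c_{00}$ for the finitely supported sequences, $(e_k)$ for
the unit vectors, $\ran x$ for the smallest interval containing $\supp x$, and
$Ex$ for the restriction of $x$ to $E\subset\N$. We write $x<y$ if
$\max\supp x<\min\supp y$, and similarly for sets and integers. Products,
quotients and inequalities of sequences are taken coordinatewise. With $(\vp_i)$
denoting independent random signs, a space has type $2$, respectively cotype
$q$, if there is $C$ such that all finite families satisfy
\[
\E\Bigl\|\sum\vp_ix_i\Bigr\|^2\le C^2\sum\|x_i\|^2,\quad\text{respectively}\quad
\Bigl(\sum\|x_i\|^q\Bigr)^{\frac1q}\le C\Bigl(\E\Bigl\|\sum\vp_ix_i\Bigr\|^2\Bigr)^{\frac12}.
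\]

We answer the question negatively, in the following strong form.

\begin{thm}\label{main}
For every $q>2$ there is a Banach space $X$ with a boundedly complete bimonotone
basis such that $X$ has type $2$ and cotype $q$, and every subspace of $X$ has
nonseparable dual. In particular $X$ has no reflexive subspace.
\end{thm}

One cannot take $q=2$, since by S. Kwapie\'n's theorem \cite{K} the space would
then be isomorphic to a Hilbert space.

\begin{cor}\label{cor}
\begin{enumerate}
\item For every $q>2$ there is an HI space of type $2$ and cotype $q$ without
reflexive subspaces.
\item For every $1<p<2$ there is an infinite dimensional space of type $p$ and
cotype $2$ without infinite dimensional reflexive quotients.
\end{enumerate}
\end{cor}

We do not know whether a $B$-convex space of cotype $2$ must have a reflexive
subspace.

It was shown in \cite{AB} that the coding of
Maurey--Rosenthal \cite{MR} and Gowers--Maurey can coexist with an upper
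$\ell_2$-estimate, provided that convex averages are replaced by their square
roots (``squared averages'') and functionals are combined in the $\ell_2$ sense.
We aim at the upper $\ell_2$-estimate only for random signs. This leaves room for
infinite special sequences with bounded partial sums, which destroy reflexivity
as in \cite{G1}. Several ingredients are borrowed. Our squared averages
are the ones with which E. Odell and Th. Schlumprecht \cite{OS} distorted
$\ell_2$. Sums over disjoint segments of a tree come from the James tree space
\cite{J4}, and the geometric weights on these sums come from \cite{PX}.

Two points are new. First, the squared averages are applied not to the
coordinates of a vector but to the sequence of its variations along the tree of
special sequences. This gives a short implicit definition of the norm. Second,
type $2$ is proved by a chaining argument on that tree, in which the infinitely
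many ways of continuing a special sequence produce only an error that can be
absorbed. Type $2$ then takes the place of the usual upper estimates for rapidly
increasing sequences in $X$.

\section{The Construction of the Space $X$}

We first define a sequence of norms on $\ell_2$, then the special sequences, and
finally $X$. The material up to Proposition \ref{OS} is a version of the
argument of \cite{OS}. We include proofs because we need it in a particular form.

Let $\varphi(k)=\log_2(k+1)$. Schlumprecht's space $S$ \cite{S} is the completion
of $c_{00}$ under the $1$-unconditional norm satisfying
\[
\|z\|_S=\max\Bigl\{\|z\|_\infty,\ \sup\frac1{\varphi(k)}\sum_{s=1}^k\|E_sz\|_S\Bigr\},
\]
the supremum being over $k\ge2$ and intervals $E_1<\dots<E_k$. Thus a sum of $k$
successive elements of $B_{S^*}$ has norm at most $\varphi(k)$.

\begin{defn}
Let $I$ be a finite interval and $M\in\N$.
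\begin{enumerate}
\item An average of size $M$ on $I$ is a vector $z=M^{-1}(z_1+\dots+z_M)$, where
$z_1<\dots<z_M$ are nonnegative elements of $B_S$ supported in $I$.
\item A squared average of size $M$ on $I$ is a vector $v\ge0$ with $\|v\|_2\le1$
and $v^2\le2zz^*$, where $z$ is an average of size $M$ on $I$ and $z^*\in B_{S^*}$
is nonnegative and supported in $I$.
\item A sequence of averages, or of squared averages, of sizes $M_i$ on intervals
$I_1<I_2<\cdots$ is rapidly increasing if $\varphi(M_i)\ge\max I_{i-1}$ for $i\ge2$.
\end{enumerate}
\end{defn}

\begin{lem}\label{exist}
Let $(\xi_l)$ be a normalized nonnegative block sequence in $\ell_2$ and $M\ge2$.
There is a finite set $F$ such that $\xi=|F|^{-1/2}\sum_{l\in F}\xi_l$ has a
restriction $v$ which is a squared average of size $M$ on $\ran\xi$, with
$\|v\|_2^2\ge1/2$.
\end{lem}

\begin{proof}
For a finitely supported probability vector $\mu$, let $D(\mu)$ be the minimum of
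$-\sum_k\mu(k)\log\phi(k)$ over the nonnegative $\phi\in B_{S^*}$ with
$\supp\phi=\supp\mu$, and let $\phi_\mu$ attain it. Differentiating along the
segment from $\phi_\mu$ to a nonnegative $\psi\in B_{S^*}$ gives
$\sum\mu\psi/\phi_\mu\le1$. Hence $z_\mu=\mu/\phi_\mu$ belongs to $B_S$.

Choose $R\ge1$ with $\log\varphi(M^R)\le R/12$. For $0\le i\le R$, split
$\{1,\dots,M^R\}$ into intervals $F$ of length $M^i$, and let $D_i$ be the mean of
the numbers $D(|F|^{-1}\sum_{l\in F}\xi_l^2)$. Testing with
$\varphi(M^R)^{-1}\sum_{l\le M^R}\phi_{\xi_l^2}$ shows that $D_R\le D_0+R/12$. So
$D_{i+1}\le D_i+1/12$ for some $i$. For some $F$ of length $M^{i+1}$, the vector
$\mu=|F|^{-1}\sum_{l\in F}\xi_l^2$ is therefore the mean of successive probability
vectors $\mu_1,\dots,\mu_M$ with
\[
D(\mu)\le\frac1M\sum_lD(\mu_l)+\frac1{12}.
\]
Put $\psi=\sum_l\phi_{\mu_l}$, $z=M^{-1}\sum_lz_{\mu_l}$, and $w=\phi_\mu/\psi$ on
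$\supp\mu$. Then $\sum\mu\log w\ge-1/12$ and $\sum\mu w=\phi_\mu(z)\le1$. Hence
$\sum\mu\,(w-1-\log w)\le1/12$. The function $w-1-\log w$ is nonnegative and
exceeds $1/6$ where $w<1/2$, so the set $\{w\ge1/2\}$ has $\mu$-measure at least
$1/2$. On this set $\xi^2=\mu=z\psi\le2z\phi_\mu$. Let $v$ be the restriction of
$\xi$ to it.
\end{proof}

If $z$ is an average of size $M$ and $E_1<\dots<E_k$ are intervals, then each
$E_s$ cuts at most two of the summands of $z$. Therefore
\begin{equation}\label{split}
\sum_{s=1}^k\|E_sz\|_S\le1+\frac{2k}M.
\end{equation}

\begin{lem}\label{ris}
Let $\rho(n)$ be the supremum of $\|z^1+\dots+z^n\|_S$ over all rapidly increasing
sequences of $n$ averages. Then $\rho(n)/n\to0$.
\end{lem}

\begin{proof}
Let $\gamma=\limsup\rho(n)/n\le1$ and $\eta>0$. Choose $C$ with
$\rho(n)\le(\gamma+\eta)n+C$ for all $n$. Let $w=z^1+\dots+z^n$ be such a sum and
let $E_1<\dots<E_k$ be intervals. Each $E_s$ contains a run of consecutive $z^i$
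and cuts at most two others, so
\[
\sum_s\|E_sw\|_S\le(\gamma+\eta)n+k(C+2).
\]
We also have $\sum_s\|E_sw\|_S\le3n+2\varphi(k)$. To see this, let $i_0$ be the
last index with $M_{i_0}<k$, if there is one. Each later average contributes at
most $3$, by \eqref{split}, and $z^{i_0}$ contributes at most $\varphi(k)$. The
sum of the earlier averages has $\ell_1$-norm at most
$\max I_{i_0-1}\le\varphi(k)$.

Use the first estimate for $k\le k_0$ and the second for $k>k_0$. Since
$\|w\|_\infty\le1$, we get
$\gamma\le\max\{(\gamma+\eta)/\varphi(2),3/\varphi(k_0)\}$. As $\eta$ and $k_0$ are
arbitrary and $\varphi(2)>1$, it follows that $\gamma=0$.
\end{proof}

Fix an increasing sequence $(n_j)$ with $n_j\ge4^{j+1}$ and, for $j\ge2$,
\[
12\,\varphi(n_{j-1})\rho(n_j)/n_j\le4^{-j-1}.
\]
Let $C_j$ be the set of vectors $n_j^{-1/2}(v_1+\dots+v_{n_j})$, where $(v_i)$ is a
rapidly increasing sequence of squared averages with $n_j<I_1$. For
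$\xi\in\ell_2$ put
\[
|\xi|_j=\max\Bigl\{2^{-j}\|\xi\|_2,\ \sup_{v\in C_j}\langle v,|\xi|\rangle\Bigr\}.
\]
This is a lattice norm, and $|\xi|_j\le\|\xi\|_2$.

\begin{prop}\label{OS}
\begin{enumerate}
\item For every nonempty finite $J\subset\N$ and every $\xi\in\ell_2$,
\[
\sum_{j\in J}|\xi|_j^2\le(3+\log_2|J|)\|\xi\|_2^2.
\]
\item For every $j$ and every normalized nonnegative block sequence $(\xi_l)$ in
$\ell_2$, there is a nonnegative $a\in c_{00}$ with $\|a\|_2=1$ and
$|\sum_la_l\xi_l|_j\ge1/2$.
\end{enumerate}
\end{prop}

\begin{proof}
Let $j<j'$, $v\in C_j$, $v'\in C_{j'}$, $n=n_j$ and $n'=n_{j'}$. We claim that
$\langle v,v'\rangle\le2^{-j}$. The summands of $v$ with $\max I_i\le n'$ do not
meet $v'$. The next summand has norm at most $n^{-1/2}\le2^{-j-1}$. Let $\tilde v$
be the sum of the remaining ones, whose sizes exceed $n'$.

We have $\tilde v^2\le2zz^*$, where $z$ is $1/n$ times the sum of the corresponding
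averages and $z^*$ is the sum of the corresponding functionals. In the same way
$v'^2\le2z'z'^*$. By \eqref{split}, $z'^*(z)\le3$. Also
$z^*(z')\le\varphi(n)\rho(n')/n'$. By the Cauchy--Schwarz inequality,
\[
\langle\tilde v,v'\rangle\le2\bigl(z'^*(z)\,z^*(z')\bigr)^{1/2}\le2^{-j'-1},
\]
and the claim follows.

Consequently, if one vector is chosen in $C_j$ for each $j\in J$ with
$j>\log_2|J|$, the Gram matrix of these vectors has norm at most $2$. There are at
most $\log_2|J|$ other indices in $J$, and $\sum4^{-j}\le1$. This proves (1).

For (2), apply Lemma \ref{exist} $n_j$ times, to successive tails of $(\xi_l)$ and
with sufficiently large sizes. We obtain sets $F_1<\dots<F_{n_j}$ and a vector
$v=n_j^{-1/2}\sum v_i\in C_j$. Put $a_l=(n_j|F_i|)^{-1/2}$ for $l\in F_i$. Then
$\langle v,\sum a_l\xi_l\rangle=n_j^{-1}\sum\|v_i\|_2^2\ge1/2$.
\end{proof}

We turn to the trees. Let $\Q$ be the set of finite sequences $t=(f_1,\dots,f_r)$,
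$r\ge0$, of nonzero vectors $f_1<\dots<f_r$ in $c_{00}$ with rational coordinates.
We regard these vectors as functionals. Write $|t|=r$ and $t^*=f_1+\dots+f_r$, and
write $s\prec t$ if $s$ is a proper initial part of $t$. Fix an injection
$\sigma:\Q\to\N$.

\begin{defn}
A tree is a subset $\T$ of $\Q$ which contains $\emptyset$ and is closed under
taking initial parts. Its elements are called nodes. A segment of $\T$ is a pair
of nodes $s\prec t$, and its trace is $[s,t)=\{u:s\preceq u\prec t\}$. If
$u\in[s,t)$ and $u^\frown f\preceq t$, then $f$ is the term of the segment issuing
from $u$. Segments are called disjoint if their traces are disjoint.
\end{defn}

Thus $t^*-s^*$ is the sum of the terms of the segment. Note that two disjoint
segments cannot have terms issuing from the same node, even different terms.

Given $q>2$, fix $0<\alpha<\alpha'<\frac12-\frac1q$. Put
$A=(\sum_{k\ge0}4^{-\alpha k}(k+3))^{1/2}$ and let $\theta>0$ satisfy
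$\theta A\le1/8$. Two more smallness conditions on $\theta$ are imposed in the
proof of Proposition \ref{type}. For a tree $\T$ and $x\in c_{00}$ define
\[
K_n(x)=\sup\Bigl(\sum_a|(t_a^*-s_a^*)(E_ax)|^2\Bigr)^{1/2},
\]
where the supremum is over all families of at most $n$ disjoint segments
$(s_a,t_a)$ of $\T$ and all intervals $E_a$. Next, for $k,j\in\N$, define
\begin{gather*}
\nu_k(x)=\bigl(x(k)^2+4^{-\alpha k}K_{2^k}(x)^2\bigr)^{1/2},\qquad
\nu(x)=(\nu_k(x))_{k\in\N},\\
\|x\|=\|\nu(x)\|_2,\qquad p_j(x)=|\nu(x)|_j .
\end{gather*}
If $\|\cdot\|$ is finite on $c_{00}$, then it is a norm and so are the $p_j$.
Finally put
\[
g_u(x)=\theta p_{\sigma(u)}(x)\quad(u\in\Q),\qquad
\Gamma_n(x)=\sup_{J\subset\Q,\ |J|\le n}\Bigl(\sum_{u\in J}g_u(x)^2\Bigr)^{1/2}.
\]
Proposition \ref{OS}(1) and the injectivity of $\sigma$ give
\begin{equation}\label{free}
\Gamma_{2^k}(x)\le\theta\sqrt{k+3}\,\|x\|,\qquad
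\Bigl(\sum_{k\ge0}4^{-\alpha k}\Gamma_{2^k}(x)^2\Bigr)^{1/2}\le\theta A\|x\|.
\end{equation}

The tree that we use is defined by induction. A superscript $d$ indicates that a
quantity is computed in $\T_d$. Let $\T_0=\{\emptyset\}$. Let $\T_{d+1}$ consist of
all $(f_1,\dots,f_r)\in\Q$ such that
\[
|f_i(x)|\le g^d_{(f_1,\dots,f_{i-1})}(x)\qquad(x\in c_{00},\ 1\le i\le r).
\]
By induction these trees increase. At most one term of a segment acts on $e_k$,
so $K_n^{d+1}(e_k)\le\Gamma_n^d(e_k)$. By \eqref{free},
$\|e_k\|^{d+1}\le1+\theta A\|e_k\|^d$, and so $\|e_k\|^d\le2$ for all $d$ and $k$.

From now on $\T=\bigcup_d\T_d$, and all quantities without a superscript refer to
this tree. Its nodes are the \emph{special sequences}. The vectors $\nu^d(x)$
increase to $\nu(x)$ and converge to it in $\ell_2$. We let $X$ be the completion
of $(c_{00},\|\cdot\|)$.

\begin{rem}\label{props}
For $x\in c_{00}$ the following hold.
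\begin{enumerate}
\item $\nu(Ex)\le\nu(x)$ for every interval $E$. Hence $(e_k)$ is a bimonotone basis
of $X$, and $g_u(Ex)\le g_u(x)$.
\item If $u^\frown f\in\T$, then $|f(x)|\le g_u(x)$.
\item If $t\in\T$, $x\ne0$ and $t^*<x$, then there is $f$ with
$\supp f\subset\ran x$, $t^\frown f\in\T$ and $f(x)\ge\frac12g_t(x)$.
\item $K_{2^k}(x)\le2^{\alpha k}\|x\|$ for $k\ge1$, and
$K_1(x)\le K_2(x)\le\sqrt2\|x\|$. In particular $\|t^*-s^*\|\le2$ for every segment.
If $b\subset\T$ is a nonempty chain closed under initial parts, then
$b^*=\lim_{t\in b}t^*$ exists coordinatewise and $\|b^*\|\le2$.
\end{enumerate}
\end{rem}

Only (3) needs an argument. Choose $d$ with $t\in\T_{d+1}$ and
$g_t^d(x)>\frac12g_t(x)$. The dual ball of the norm $g_t^d$ on $\mathbb R^{\ran x}$
is a convex body, so it contains a rational $f$ with $f(x)>\frac12g_t(x)$. Since
(1) also holds for $\T_d$, we have $|f|\le g_t^d$ on all of $c_{00}$. Thus
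$t^\frown f\in\T_{d+1}$.

\section{Preliminary Estimates}

The main purpose of this section is to determine the type and cotype of $X$. The
letter $C$ denotes constants which depend only on $\alpha$, and not on $\theta$.
Let $V_n(x)$ be defined like $K_n(x)$, but with every $E_a$ equal to $\N$.

\begin{rem}\label{restr}
$K_n(x)\le V_n(x)+2\Gamma_n(x)$.
\end{rem}

\begin{proof}
The terms of a segment whose ranges lie in an interval $E$ form a subsegment,
possibly empty. At most two other terms act on $Ex$. If such a term $f$ issues
from $u$, then $|f(Ex)|\le g_u(x)$. For disjoint segments these nodes $u$ are
distinct.
\end{proof}

In the next two lemmas $x_1,\dots,x_N\in c_{00}$ are fixed. We write
\[
G=\sum_i\vp_ix_i,\qquad \Lambda=\Bigl(\sum_i\|x_i\|^2\Bigr)^{1/2},\qquad
\Omega=(\E\|G\|^2)^{1/2}.
\]
For $s\preceq t$ let $\Delta(s,t)=(\sum_i|(t^*-s^*)(x_i)|^2)^{1/2}$. Let $W_n$ be
the supremum of $(\sum_a\Delta(s_a,t_a)^2)^{1/2}$ over families of at most $n$
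disjoint segments. Since $\Delta(s,t)^2=\E|(t^*-s^*)(G)|^2$, both
$\sum_iK_n(x_i)^2$ and $\E K_n(G)^2$ are upper bounds for $W_n^2$. Therefore
\begin{equation}\label{W}
\sum_{m\ge0}4^{-\alpha m}W_{2^m}^2\le3\min(\Lambda,\Omega)^2.
\end{equation}

\begin{lem}\label{hit}
For every $n$ there is $Z\subset\T$ with $|Z|<n$ such that
$\Delta(s,t)\le W_n/\sqrt n$ whenever $[s,t)\cap Z=\emptyset$.
\end{lem}

\begin{proof}
Call a segment large if $\Delta(s,t)>W_n/\sqrt n$. There cannot be $n$ disjoint
large segments. Moreover $|s|$ is bounded over the large segments, because the
$x_i$ are finitely supported.

Start with $Z=\emptyset$. Among the large segments whose traces miss $Z$, choose
$(s,t)$ with $|s|$ maximal, add $s$ to $Z$, and repeat. A segment $(s',t')$ chosen
after $(s,t)$ has $|s'|\le|s|$. If the two traces had a common node $u$, we would
have $s'\preceq s\preceq u$ and so $s\in[s',t')$, which is excluded. Thus the chosen
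segments are disjoint, and the process stops after fewer than $n$ steps.
\end{proof}

The next lemma contains the chaining argument. It replaces the supremum over all
segments by finite families of seminorms.

\begin{lem}[Decomposition Lemma]\label{dec}
For each $m\ge0$ there are numbers $\beta_m,\gamma_m\ge0$ and a family $\HH_m$ of
at most $2^{m+3}$ seminorms, repetitions allowed, with the following properties.
\begin{enumerate}
\item $\sum_m2^{(1-2\alpha)m}\beta_m^2\le C\min(\Lambda,\Omega)^2$ and
$\sum_m2^{(1-2\alpha)m}\gamma_m^2\le C\theta^2\Omega^2$.
\item Every $h\in\HH_m$ satisfies
\[
(\E h(G)^2)^{1/2}\le\beta_m+\gamma_m,\qquad
\Bigl(\sum_ih(x_i)^2\Bigr)^{1/2}\le\beta_m+\sqrt N\gamma_m.
\]
\item Let $H_{m,n}(x)$ be the $\ell_2$-norm of the $n$ largest of the numbers
$h(x)$, $h\in\HH_m$ (of all of them, if there are fewer than $n$). For $x$ in the
span of the $x_i$,
\[
K_n(x)\le2\Gamma_n(x)+2\sum_{m\ge0}H_{m,n}(x).
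\]
\end{enumerate}
\end{lem}

\begin{proof}
Put $\delta_m=2^{-m/2}W_{2^m}$, $\eta_m=2^{-m/2}\theta\sqrt{m+3}\,\Omega$ and
$\bar g(u)=(\E g_u(G)^2)^{1/2}$. By \eqref{free}, fewer than $2^m$ nodes satisfy
$\bar g(u)>\eta_m$. Let $Z_m$ consist of the root $\emptyset$ and, for each
$m'\le m$, of the nodes with $\bar g(u)>\eta_{m'}$ and the nodes given by Lemma
\ref{hit} for $n=2^{m'}$. These sets increase, $Z_0=\{\emptyset\}$,
$|Z_m|\le2^{m+2}$, and
\begin{equation}\label{Z}
\Delta(s,t)\le\delta_m\ \text{ if }[s,t)\cap Z_m=\emptyset,\qquad
\bar g(u)\le\eta_m\ \text{ if }u\notin Z_m.
\end{equation}
Also $\bar g(\emptyset)\le\eta_0$.

For $t\ne\emptyset$, let $\pi_m(t)$ be the longest $u\in Z_m$ with $u\prec t$, and
let $\tau_m(t)$ be the initial part of $t$ of length $|\pi_m(t)|+1$. Put
$\pi_m(\emptyset)=\tau_m(\emptyset)=\emptyset$. By \eqref{Z},
\begin{equation}\label{tau}
\Delta(\tau_m(t),t)\le\delta_m.
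\end{equation}
We define a seminorm $h_{m,u}$ for each $u\in Z_m$. Let
$h_{0,\emptyset}=g_\emptyset$. For $m\ge1$ let $h_{m,u}=0$ if $u\in Z_{m-1}$, and let
\[
h_{m,u}(x)=|(u^*-\tau_{m-1}(u)^*)(x)|+g_u(x)\qquad\text{if }u\in Z_m\setminus Z_{m-1}.
\]
Let $\HH_m$ be the concatenation of the two families $(h_{m,u})_{u\in Z_m}$ and
$(h_{m,\pi_m(u)})_{u\in Z_m}$. Set $\beta_0=0$ and $\gamma_0=\eta_0$, and for
$m\ge1$ set $\beta_m=\delta_{m-1}$ and $\gamma_m=\eta_{m-1}$. Then (1) follows from
\eqref{W}. Property (2) follows from \eqref{Z}, \eqref{tau} and the inequality
$g_u(x_i)\le\bar g(u)$, which holds by convexity.

To prove (3), fix $x$ in the span of the $x_i$ and put
\[
\Psi_0(t)=\tau_0(t)^*(x),\qquad
\Psi_m(t)=(\tau_m(t)^*-\tau_{m-1}(t)^*)(x)\quad(m\ge1).
\]
Since $\delta_m\to0$ by \eqref{W}, inequality \eqref{tau} gives
$t^*(x)=\sum_m\Psi_m(t)$. We claim that
\begin{equation}\label{Psi}
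|\Psi_m(t)|\le h_{m,\pi_m(t)}(x).
\end{equation}
For $t=\emptyset$ this is trivial, and for $m=0$ it is Remark \ref{props}(2).
Otherwise let $u=\pi_m(t)$. If $u\in Z_{m-1}$, then $\tau_m(t)=\tau_{m-1}(t)$ and
$\Psi_m(t)=0$. If $u\notin Z_{m-1}$, then $\tau_{m-1}(t)=\tau_{m-1}(u)$, while
$\tau_m(t)^*-u^*$ is a single term issuing from $u$. So \eqref{Psi} again follows
from Remark \ref{props}(2).

Now let $(s,t)$ be a segment. If its trace misses $Z_m$, then $\tau_i(s)=\tau_i(t)$
for $i\le m$, and hence $\Psi_m(s)=\Psi_m(t)$. Otherwise let $u'$ be the shortest
and $u''$ the longest node in $[s,t)\cap Z_m$. Then $\pi_m(t)=u''$ and
$\pi_m(s)=\pi_m(u')$, so \eqref{Psi} yields
\[
|\Psi_m(t)-\Psi_m(s)|\le h_{m,u''}(x)+h_{m,\pi_m(u')}(x).
\]
Disjoint segments have distinct nodes $u'$ and distinct nodes $u''$. Hence any
family of at most $n$ disjoint segments satisfies
\[
\Bigl(\sum_a|\Psi_m(t_a)-\Psi_m(s_a)|^2\Bigr)^{1/2}\le2H_{m,n}(x).
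\]
Summing over $m$ we obtain $V_n(x)\le2\sum_mH_{m,n}(x)$, and Remark \ref{restr}
completes the proof.
\end{proof}

\begin{prop}\label{type}
If $\theta$ is small enough, depending only on $\alpha$ and $\alpha'$, then $X$ has
type $2$ and cotype $q$.
\end{prop}

\begin{proof}
Let $x_1,\dots,x_N\in c_{00}$ and keep the notation above. We begin with type. Fix
$r>2$ with $\lambda=\frac12-\frac1r>\alpha$. By H\"older's inequality,
\[
H_{m,n}(G)\le\min(n,2^{m+3})^\lambda\Bigl(\sum_{h\in\HH_m}h(G)^r\Bigr)^{1/r}.
\]
Kahane's inequality (see \cite{M}) and Lemma \ref{dec}(2) give
$(\E h(G)^r)^{1/r}\le C(\beta_m+\gamma_m)$. With
$c_m=2^{(1/2-\alpha)m}(\beta_m+\gamma_m)$ we obtain
\[
2^{-\alpha k}\bigl(\E H_{m,2^k}(G)^2\bigr)^{1/2}\le
\begin{cases}
Cc_m2^{-\alpha(k-m)},&m\le k,\\
Cc_m2^{-(\lambda-\alpha)(m-k)},&m>k.
\end{cases}
\]
The right side is $c_m$ times a summable function of $k-m$. Therefore
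\begin{align*}
\Omega&\le(\E\|G\|_2^2)^{1/2}+\Bigl(\sum_k4^{-\alpha k}\E K_{2^k}(G)^2\Bigr)^{1/2}\\
&\le\Lambda+2\theta A\Omega+C\|(c_m)\|_2\le C_0\Lambda+C_0\theta\Omega,
\end{align*}
where $C_0$ depends only on $\alpha$. The second inequality uses Lemma \ref{dec}(3),
\eqref{free}, and the inequalities of Minkowski and Young. The third uses Lemma
\ref{dec}(1). We require that $C_0\theta\le1/2$. Then $\Omega\le2C_0\Lambda$, so $X$
has type $2$.

For cotype put $b_m=\beta_m+\sqrt N\gamma_m$ and $c_m'=2^{(1/2-\alpha)m}b_m$. By
Lemma \ref{dec}(2), the sum $\sum_iH_{m,n}(x_i)^2$ is at most $2^{m+3}b_m^2$, and it
is also at most $Nnb_m^2$. Thus
\[
2^{-\alpha k}\Bigl(\sum_iH_{m,2^k}(x_i)^2\Bigr)^{1/2}
\le3c_m'\,2^{\alpha(m-k)}\min(1,N2^{k-m})^{1/2}.
\]
Since $0<\alpha<1/2$, we have
$\sum_{d\in\mathbb Z}2^{\alpha d}\min(1,N2^{-d})^{1/2}\le CN^\alpha$. Arguing as
before, and using $\sum_i\|x_i\|_2^2=\E\|G\|_2^2\le\Omega^2$, we get
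\[
\Lambda\le\Omega+2\theta A\Lambda+CN^\alpha(1+\theta\sqrt N)\Omega.
\]
Let $\kappa(N)$ be the best constant in the inequality $\Lambda\le\kappa(N)\Omega$
for $N$ vectors. As $2\theta A\le1/4$, we have shown that
$\kappa(N)\le C_1N^\alpha(1+\theta\sqrt N)$, with $C_1$ depending only on $\alpha$.
Choose $N_0\ge2$ with $2C_1N_0^\alpha\le N_0^{\alpha'}$, and require that
$\theta\le N_0^{-1/2}$. Then $\kappa(N_0)\le N_0^{\alpha'}$.

The function $\kappa$ is nondecreasing. It is also submultiplicative: split $NN'$
vectors into $N'$ groups, and apply the inequality first within each group and then
to the random sums of the groups. Hence $\kappa(N)\le(N_0N)^{\alpha'}$ for all $N$.
If $\|x_1\|\ge\dots\ge\|x_N\|$, applying this to the first $n$ vectors gives
$\|x_n\|\le N_0^{\alpha'}n^{\alpha'-1/2}\Omega$. Since $q(\frac12-\alpha')>1$, it
follows that $X$ has cotype $q$.
\end{proof}

We fix such a $\theta$ for the rest of the paper.

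\begin{prop}\label{bc}
The basis of $X$ is boundedly complete.
\end{prop}

\begin{proof}
Otherwise there is a block sequence $(y_l)$ with $\|y_l\|\ge1$ whose partial sums
$w_L$ are bounded. By Remark \ref{props}(1), the vectors $\nu(w_L)$ increase to some
$\xi\in\ell_2$, and $\nu(y_l)\le\xi$ for all $l$. Fix $k_0$ with
$\|(k_0,\infty)\xi\|_2\le1/4$. For all $l$ with $k_0<y_l$ we then have
\begin{equation}\label{low}
\Bigl(\sum_{k\le k_0}4^{-\alpha k}K_{2^k}(y_l)^2\Bigr)^{1/2}\ge\frac34\|y_l\|.
\end{equation}
Call a segment $l$-internal if $\max\supp u^*\in\ran y_l$ for every $u$ in its
trace. Let $\omega_l$ be the supremum of $|(t^*-s^*)(Ey_l)|$ over the $l$-internal
segments and the intervals $E\subset\ran y_l$.

Given any segment, discard the terms whose ranges miss $\ran y_l$, and then discard
the first remaining term. What is left is empty or $l$-internal. Hence
$K_n(y_l)\le\sqrt n\,\omega_l+\Gamma_n(y_l)$. By \eqref{free} and \eqref{low}, there
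is $\omega>0$ such that $\omega_l>\omega$ for all large $l$. Segments which are
internal for different $l$ are disjoint. So for each $k$ we have
$K_{2^k}(w_L)\ge2^{k/2}\omega$ when $L$ is large. This contradicts
$K_{2^k}(w_L)\le2^{\alpha k}\sup_L\|w_L\|$.
\end{proof}

\section{Every Subspace of $X$ Has Nonseparable Dual}

By a block subspace we mean the closed span of a block sequence of $(e_k)$.
Theorem \ref{main} will be deduced from the following statement, in which the
constant does not depend on $j$.

\begin{prop}\label{key}
There is $c>0$ such that, for every block subspace $Y$ of $X$ and every $j\in\N$,
some $x\in Y\cap c_{00}$ satisfies $\|x\|=1$ and $p_j(x)\ge c$.
\end{prop}

We first give the deduction.

\begin{proof}[Proof of Theorem \ref{main}]
In view of Propositions \ref{type} and \ref{bc}, only the assertion about duals
remains. Every subspace of $X$ contains an isomorphic copy of a block subspace, so
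it suffices to consider a block subspace $Y$.

List the nonempty finite sequences $e$ of zeros and ones in order of increasing
length, and let $e^-$ denote $e$ without its last entry. Put
$t_\emptyset=\emptyset$. Following the list, we choose $x_e$, $f_e$ and $t_e$. By
Proposition \ref{key}, applied to a tail of $Y$, there is a normalized
$x_e\in Y\cap c_{00}$ which lies after all the vectors chosen earlier and satisfies
$p_{\sigma(t_{e^-})}(x_e)\ge c$. By Remark \ref{props}(3) there is $f_e$ such that
\[
\supp f_e\subset\ran x_e,\qquad t_e:=(t_{e^-})^\frown f_e\in\T,\qquad
f_e(x_e)\ge\theta c/2.
\]
For $\zeta\in\{0,1\}^\N$, the coordinatewise sum $b_\zeta^*=\sum_nf_{\zeta|n}$ belongs
to $X^*$, by Remark \ref{props}(4). If $\zeta|n\ne\zeta'|n$, then
$b_\zeta^*(x_{\zeta|n})\ge\theta c/2$ and $b_{\zeta'}^*(x_{\zeta|n})=0$. So the
restrictions of these functionals to $Y$ form an uncountable
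$\theta c/2$-separated subset of $Y^*$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
The space $X$ contains neither $c_0$, nor $\ell_1$, nor a reflexive subspace. By
\cite{J1} it has no unconditional basic sequence. Gowers' dichotomy \cite{G2} says
that every infinite dimensional space contains an unconditional basic sequence or an
HI subspace. This gives (1).

For (2), take $q=p/(p-1)$ and let $X_*$ be the closed span of the coordinate
functionals. By Proposition \ref{bc}, $X$ is the dual of $X_*$. The dual of a space
of type $2$ has cotype $2$, and by Pisier's theorem \cite{P} the dual of a
$B$-convex space of cotype $q$ has type $p$. So $X_*\subset X^*$ has both properties.
The dual of an infinite dimensional quotient of $X_*$ is a subspace of $X$, and is
therefore not reflexive.
\end{proof}

It remains to prove Proposition \ref{key}, for which we need two lemmas. The first
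adapts a familiar argument about weakly null sequences in tree spaces (compare
\cite{G1}).

\begin{lem}\label{wn}
Let $(y_l)$ be a normalized weakly null block sequence in $X$ and let $n\in\N$.
There is a set $F$ with $|F|=n$ such that every vector $y=\sum_{l\in F}\pm y_l$
satisfies
\[
K_r(y)\le8\sqrt r+3\Gamma_r(y)\qquad(r\in\N).
\]
\end{lem}

\begin{proof}
Choose $m\ge1$ with $2^{(\alpha-1/2)m}\le1/n$ and put $M=2^m$. By Lemma \ref{hit},
applied to the single vector $y_l$, and Remark \ref{props}(4), there is a set of
nodes $Z^l=\{u_{l,1},\dots,u_{l,M}\}$, listed with repetitions, such that
\begin{equation}\label{avoid}
|(t^*-s^*)(y_l)|\le1/n\qquad\text{whenever }[s,t)\cap Z^l=\emptyset.
\end{equation}
Let $b_{l,a}=\{u:u\preceq u_{l,a}\}$ and $B_l=\bigcup_{a\le M}b_{l,a}$. Since $\T$ is
countable, we may pass to a subsequence so that, for each $a$, the indicator of
$b_{l,a}$ converges pointwise to the indicator of a set $b_a$. Each $b_a$ is a chain,
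finite or infinite, which is closed under initial parts. Let $B=\bigcup_{a\le M}b_a$.

Each $B_l$ is finite, and a node outside $B$ belongs to only finitely many of the
$B_l$. After passing to a further subsequence, we therefore have
$B_l\cap B_{l'}\subset B$ for $l\ne l'$. As $(y_l)$ is weakly null, we can choose $F$
with $|F|=n$ and $|b_a^*(y_l)|\le1/n$ for all $l\in F$ and $a\le M$.

Let $y=\sum_{l\in F}\pm y_l$ and let $(s,t)$ be a segment. We consider three cases.

If $t\in B$, then $(t^*-s^*)(y)=b_a^*(Ey)$ for some $a$ and some interval $E$. The
interval cuts at most two of the $y_l$, and each of these contributes at most $2$.
The others contribute at most $1$ in total. So $|(t^*-s^*)(y)|\le5$.

If $s\notin B$, then the trace lies outside $B$. It meets at most one of the sets
$Z^l$. Indeed, if it contained $u\in Z^l$ and $u'\in Z^{l'}$ with $u\preceq u'$ and
$l\ne l'$, we would have $u\in B_l\cap B_{l'}\subset B$. By \eqref{avoid},
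$|(t^*-s^*)(y)|\le2+1=3$.

If $s\in B$ and $t\notin B$, let $u$ be the longest initial part of $t$ in $B$. Then
$u\in[s,t)$. The segment splits into a part covered by the first case, the term
issuing from $u$, and a part covered by the second case; the two outer parts may be
empty. So $|(t^*-s^*)(y)|\le8+g_u(y)$.

For disjoint segments the nodes $u$ in the third case are distinct. Hence
$V_r(y)\le8\sqrt r+\Gamma_r(y)$, and we conclude by Remark \ref{restr}.
\end{proof}

\begin{lem}\label{escape}
For every block subspace $Y$ and every $k_0\in\N$ there is a normalized
$y\in Y\cap c_{00}$ with $k_0<y$ and $\|(k_0,\infty)\nu(y)\|_2>1/2$.
\end{lem}

\begin{proof}
Having type $2$, the space $X$ does not contain $\ell_1$. By Rosenthal's theorem
\cite{R}, the normalized block basis of $Y$ has a weakly Cauchy subsequence. Taking
differences and normalizing, we obtain a normalized weakly null block sequence
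$(y_l)$ in $Y$ with $k_0<y_1$.

Given $n$, let $F$ be as in Lemma \ref{wn}. Since $X$ has cotype $q$, there are signs
such that $y=\sum_{l\in F}\pm y_l$ satisfies $\|y\|\ge n^{1/q}/C_q$, where $C_q$ is the
cotype constant. The first $k_0$ coordinates of $y$ vanish, so Lemma \ref{wn} and
\eqref{free} give
\[
\|[1,k_0]\nu(y)\|_2\le8\Bigl(\sum_{k\le k_0}2^k\Bigr)^{1/2}+\frac38\|y\|.
\]
For large $n$ the right side is less than $\|y\|/2$. Then $y/\|y\|$ is the required
vector.
\end{proof}

\begin{proof}[Proof of Proposition \ref{key}]
Repeated use of Lemma \ref{escape} produces a normalized block sequence $(y_l)$ in $Y$
and finite intervals $I_1<I_2<\cdots$ such that $\|I_l\nu(y_l)\|_2\ge1/2$. Put
\[
\xi_l=I_l\nu(y_l)/\|I_l\nu(y_l)\|_2.
\]
By Proposition \ref{OS}(2) there is a nonnegative $a\in c_{00}$ with $\|a\|_2=1$ and
$|\sum a_l\xi_l|_j\ge1/2$. Let $T$ be the type $2$ constant of $X$, and choose signs
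so that $x=\sum\pm a_ly_l$ satisfies $\|x\|\le T$.

Whatever the signs are, Remark \ref{props}(1) gives
$\nu(x)\ge a_l\nu(y_l)\ge\frac12a_l\xi_l$ for every $l$. The $\xi_l$ are disjointly
supported, so $\nu(x)\ge\frac12\sum a_l\xi_l$. Since $|\cdot|_j$ is a lattice norm,
$p_j(x)\ge1/4$. Thus $x/\|x\|$ satisfies the proposition with $c=1/(4T)$.
\end{proof}

\end{document}
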